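\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\At}{\operatorname{At}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Non-isometric $L^p$-rigidity]{Non-isometric rigidity of twisted $L^p$-operator algebras of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider isomorphisms of reduced twisted group $L^p$-operator algebras on which no norm condition is imposed. Let $p\in(1,\infty)\setminus\{2\}$, and let $G$ and $H$ be second countable locally compact groups. Suppose that $F^p_\lambda(G,\sigma)$ and $F^p_\lambda(H,\kappa)$ are conjugate by an invertible operator, or that $G$ is compact and they are isomorphic as complex algebras. We prove that each of the two groups is then locally a quotient of the other. In particular, the Lie algebra of a Lie group is recovered. For infinite compact abelian groups we also prove the converse. This classifies their algebras of $L^p$-multipliers up to isomorphism, and their systems of characters up to equivalence after rearrangement.
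\end{abstract}

\maketitle

\section{Introduction}

The operator algebras generated by the regular representation of a locally compact group on $L^2$ retain little of the local structure of the group. All infinite compact metrizable abelian groups have the same $C^*$-algebra, and the von Neumann algebras of $\mathbb R$ and $\mathbb R^2$ are unitarily equivalent. On $L^p$ with $p\neq2$ the situation is different. Extending Wendel's theorem \cite{Wendel}, Gardella and Thiel \cite{GT} recovered $G$ from the isometric isomorphism class of $F^p_\lambda(G)$. Hetland and Ortega \cite{HO} recovered both $G$ and the cohomology class of $\sigma$ from that of $F^p_\lambda(G,\sigma)$. There are analogous results for groupoids and crossed products \cite{CGT,HO,GPT,GG,GR}.

These theorems concern isometric or contractive maps. Their proofs use Lamperti's theorem or hermitian elements, and neither survives a change to an equivalent norm. It is natural to ask how much of the rigidity is left without them.

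For $L^1$-algebras of abelian groups the answer is due to Cohen \cite{Cohen}, after work of Rudin \cite{Rudin} on the circle. Kalton and Wood \cite{KW} treated isomorphisms of $L^1$-algebras whose norm is close to one. For $1<p<\infty$ the closest result known to us is that of Lebedev and Olevskii \cite{LO}: a unimodular $L^p$-multiplier on $\mathbb R^n$ with bounded powers has piecewise affine phase. For compact abelian groups the question contains a problem on rearrangements: can the Walsh system be reordered so as to become equivalent to the trigonometric system in $L^p$? Hinrichs and Wenzel \cite{HW} excluded a number of particular rearrangements.

In this paper we show that the local structure of the group survives. Call $H$ a \emph{local quotient} of $G$ if there is a continuous local homomorphism from $G$ to $H$ that maps neighbourhoods of the unit onto neighbourhoods of the unit. Our first main result (Theorem \ref{main}) says that $G$ and $H$ are local quotients of each other in either of two situations:
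\begin{itemize}
\item the groups are arbitrary, and their twisted convolution algebras are conjugate by some invertible operator $L^p(G)\to L^p(H)$;
\item one group is compact, and $F^p_\lambda(G,\sigma)\cong F^p_\lambda(H,\kappa)$ as abstract algebras.
\end{itemize}
Consequently the Lie algebra of any real or $\ell$-adic Lie group is an invariant. Simply connected Lie groups, and connected Lie groups with trivial centre, are classified by their convolution algebras up to similarity (Corollary \ref{lie}).

Our second main result (Theorem \ref{abelian}) shows that this conclusion is the correct one. Two infinite compact metrizable abelian groups have isomorphic $L^p$-operator algebras if and only if each is a local quotient of the other. This is also equivalent to their characters being equivalent in $L^p$ after a rearrangement. Thus no rearrangement of the Walsh system is equivalent to the trigonometric system, and the multiplier algebras of the tori $\mathbb T^n$ are pairwise non-isomorphic. On the other hand, groups that are not even locally isomorphic can have similar algebras.

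The substitute for Lamperti's theorem is the following fact. For $p<2$, every convolution operator on $L^p(H)$ has a countable set of \emph{atoms} in $H$, and the atoms of a product are products of atoms. A category argument then organizes the atoms of a bounded representation of $G$ into local homomorphisms, and a transference argument shows that one of these is open. Several ingredients are borrowed. Square functions are used to locate disjoint pieces of an operator on $L^p$ in \cite{JMST}. Local $L^2$-estimates for convolution operators appear in \cite{CF}. The way we deduce that a limit measure is atomic is that of Lions's concentration-compactness lemma \cite{Lions}, and transference is due to Calder\'on, Coifman, Weiss and Herz (see \cite{CW}). The converse uses a periodization in the manner of Jodeit \cite{Jodeit} and Pe\l czy\'nski's decomposition method \cite{Pel}.

We point out the limits of these results. For non-compact groups we need the isomorphism to be implemented by an operator, and we do not know whether this hypothesis can be removed. Also, being local, our theorems say nothing about two discrete groups, and they do not recover the cocycle.

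Here is an outline. Section 2 collects two facts on vector valued $L^p$-spaces. In Section 3 we introduce the twisted convolution algebras and the atoms of their elements. Section 4 produces the local homomorphisms. The rigidity theorem is proved in Section 5, and the classification for compact abelian groups in Section 6.

\section{Operators on vector valued $L^p$-spaces}

Throughout, groups are locally compact, Hausdorff and second countable, $e$ is the unit, and $|\cdot|$ is a left Haar measure. Measure spaces are $\sigma$-finite, and $p'$ is the exponent conjugate to $p$.

We use the Marcinkiewicz--Zygmund theorem in the following form. Let $T\colon L^p(\Omega_1)\to L^p(\Omega_2)$ be bounded, and let $\mathcal H$ be a separable Hilbert space. Then $T\otimes\mathrm{id}$ extends to an operator $L^p(\Omega_1;\mathcal H)\to L^p(\Omega_2;\mathcal H)$ of the same norm. By Fubini's theorem the same is true with $\mathcal H$ replaced by $L^p(\Omega;\mathcal H)$. We usually denote these extensions by $T$ again. Strong convergence of bounded sequences passes to the extensions.

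The next lemma is a variant of Pitt's theorem.

\begin{lemma}\label{tight}
Let $1<p<2$, let $\mathcal K$ be a Hilbert space, let $\mathcal E$ be a Banach space, and let $S\colon\mathcal K\to L^p(G;\mathcal E)$ be bounded. For every $\varepsilon>0$ there is a compact set $K\subseteq G$ with $\norm{1_{G\setminus K}S}\le\varepsilon$.
\end{lemma}

\begin{proof}
Otherwise we find, inductively, disjoint compact sets $K_i$ and unit vectors $\xi_i$ with $\norm{1_{K_i}S\xi_i}>\varepsilon$. Averaging over independent signs $r_i$ and using convexity gives
\[
N\varepsilon^p\le\sum_{i=1}^N\mathbb E\Big\|1_{K_i}S\sum_{j=1}^Nr_j\xi_j\Big\|^p
\le\norm{S}^p\,\mathbb E\Big\|\sum_{j=1}^Nr_j\xi_j\Big\|^p\le\norm{S}^pN^{p/2}.
\]
This is false for large $N$.
\end{proof}

\section{Twisted convolution algebras and their atoms}

Let $\kappa$ be a normalized continuous $2$-cocycle on $H$, and let $1<p<\infty$. On $L^p(H)$ put
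\[
(\lambda_y\xi)(x)=\kappa(y,y^{-1}x)\xi(y^{-1}x),\qquad
(\rho_y\xi)(x)=\overline{\kappa(x,y)}\xi(xy).
\]
Then $\lambda_y\lambda_z=\kappa(y,z)\lambda_{yz}$, and $\lambda_y$ commutes with $\rho_z$ \cite[Section 3]{HO}. For $f\in L^1(H)$, the operator $\lambda(f)=\int f(y)\lambda_y\,dy$ is twisted convolution by $f$. The norm closure of these operators is $F^p_\lambda(H,\kappa)$. We write $CV_p(H,\kappa)$ for the commutant of $\{\rho_y:y\in H\}$. The same symbols $\lambda,\rho$ are used for a second pair $(G,\sigma)$.

If $f_j\in C_c(H)$ are probability densities whose supports shrink to $e$, then $b_j=\lambda(f_j)$ is a contractive approximate identity of $F^p_\lambda(H,\kappa)$, and $b_j\to1$ strongly.

\begin{definition}
A \emph{convolution algebra} of $(H,\kappa)$ on $L^p$ is an algebra $A$ with $F^p_\lambda(H,\kappa)\subseteq A\subseteq CV_p(H,\kappa)$. Convolution algebras $A$ of $(G,\sigma)$ and $A'$ of $(H,\kappa)$ are \emph{similar} if $WAW^{-1}=A'$ for some bounded invertible operator $W\colon L^p(G)\to L^p(H)$.
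\end{definition}

Besides the two extreme cases, this includes the pseudomeasures and the bicommutant of $\lambda(H)$.

\begin{remark}\label{dual}
The adjoint for the pairing $\int\xi\overline\eta$ is a conjugate-linear anti-isomorphism from $CV_p(H,\kappa)$ onto $CV_{p'}(H,\kappa)$, and it maps $F^p_\lambda(H,\kappa)$ onto $F^{p'}_\lambda(H,\kappa)$. So a similarity $W$ at exponent $p$ gives the similarity $(W^*)^{-1}$ at exponent $p'$. An isomorphism $\Phi$ gives the isomorphism $a\mapsto\Phi(a^*)^*$.
\end{remark}

For the rest of this section we assume that $1<p<2$.

\begin{lemma}\label{square}
Let $\omega\ge0$ be a bounded Borel function on $H$ vanishing outside a compact set, and let $\mathcal H=L^2(H,\omega\,dy)$. For $\zeta\in L^p(H)$ put $(\Sigma\zeta)(x)(y)=(\rho_y\zeta)(x)$. If $\Sigma\zeta\in L^p(H;\mathcal H)$ and $T\in CV_p(H,\kappa)$, then $\Sigma T\zeta=T\Sigma\zeta$. For finitely many such functions $\zeta_i$ we have
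\begin{multline}\label{sq}
\int\Big(\int\omega(x^{-1}z)\sum_i|T\zeta_i(z)|^2dz\Big)^{p/2}dx\\
\le\norm{T}^p\int\Big(\int\omega(x^{-1}z)\sum_i|\zeta_i(z)|^2dz\Big)^{p/2}dx .
\end{multline}
\end{lemma}

\begin{proof}
Pairing the values of $\Sigma\zeta$ with a bounded $f\in\mathcal H$ gives the $L^p$-valued integral $\int\overline{f(y)}\omega(y)\rho_y\zeta\,dy$. The operator $T$ commutes with this integral. Letting $f$ run through a countable separating family, we get $T\Sigma\zeta=\Sigma T\zeta$. Inequality \eqref{sq} is the Marcinkiewicz--Zygmund theorem for the Hilbert space $\bigoplus_i\mathcal H$.
\end{proof}

Fix an open, symmetric, relatively compact neighbourhood $B$ of $e$ in $H$. From now on $\Sigma$ and $\mathcal H=L^2(B)$ refer to $\omega=1_B$, and
\[
\norm{\zeta}_B=\norm{\Sigma\zeta}=\Big(\int\norm{1_{xB}\zeta}_2^p\,dx\Big)^{1/p}.
\]
This norm is monotone in $|\zeta|$, and $\norm{T\zeta}_B\le\norm T\norm\zeta_B$ for $T\in CV_p(H,\kappa)$.

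On functions supported in a fixed compact set $K$, the norm $\norm\cdot_B$ is equivalent to $\norm\cdot_2$. Indeed, the integrand vanishes off $KB$, which gives one inequality. For the other, cover $K$ by finitely many sets $zV$ with $V$ open and $V^{-1}V\subseteq B$, and note that $zV\subseteq xB$ for $x\in zV$. In particular, $1_KT1_{K'}$ is bounded on $L^2(H)$ whenever $K$ and $K'$ are compact.

Fix a decreasing basis $(U_n)$ of open neighbourhoods of $e$ contained in $B$. A sequence $(\xi_n)$ is \emph{concentrating} if $\xi_n\in L^2(U_n)$ and $\norm{\xi_n}_2\le1$. Subsequences of concentrating sequences are concentrating.

\begin{definition}
For $T\in CV_p(H,\kappa)$ and $x\in H$, put
\[
a_T(x)=\lim_n\norm{1_{xU_n}T1_{U_n}}_{L^2\to L^2}.
\]
The set of \emph{atoms} of $T$ is $\At(T)=\{x\in H:a_T(x)>0\}$.
\end{definition}

For example, $\At(\lambda_h)=\{h\}$.

\begin{lemma}\label{atomic}
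Let $T\in CV_p(H,\kappa)$, and let $(\xi_{n,i})_n$, $1\le i\le N$, be concentrating sequences. Suppose that the measures $\sum_i|T\xi_{n,i}|^2dx$ converge vaguely to $\mu$. Then $\mu$ is purely atomic, and
\[
\sum_{x\in H}\mu(\{x\})^{p/2}\le N^{p/2}\norm T^p.
\]
\end{lemma}

\begin{proof}
Let $V$ be an open, symmetric, relatively compact neighbourhood of $e$, and let $\omega\in C_c(V)$ with $0\le\omega\le1$. For large $n$ we have
\[
\int\omega(x^{-1}z)\sum_i|\xi_{n,i}(z)|^2dz\le N1_V(x)\qquad(x\in H).
\]
Apply \eqref{sq} and Fatou's lemma, and then let $\omega$ increase to $1_V$. This gives
\begin{equation}\label{reverse}
\int\mu(xV)^{p/2}dx\le N^{p/2}\norm T^p|V|.
\end{equation}

Let $\nu\le\mu$ be non-atomic with compact support. Then $\delta_V=\sup_x\nu(xV)$ tends to $0$ as $V$ shrinks to $e$. By \eqref{reverse},
\[
\nu(H)|V|=\int\nu(xV)\,dx\le\delta_V^{1-p/2}N^{p/2}\norm T^p|V|.
\]
Hence $\nu=0$, and $\mu$ is purely atomic.

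Given finitely many distinct points $z_j$, choose $V$ such that the sets $z_jV$ are disjoint. Since $\mu(xV)\ge\mu(\{z_j\})$ for $x\in z_jV$, the stated bound follows from \eqref{reverse}.
\end{proof}

The measures in Lemma \ref{atomic} are uniformly bounded on compact sets, so vague limits exist along subsequences.

\begin{proposition}\label{atoms}
Let $S,T\in CV_p(H,\kappa)$.
\begin{enumerate}
\item The set $\{x:a_T(x)>\delta\}$ is finite for every $\delta>0$. Hence $\At(T)$ is countable.
\item For every $\varepsilon>0$ there is a finite set $E\subseteq\At(T)$ such that
\[
\limsup_n\norm{1_{H\setminus O}T\xi_n}_B\le\varepsilon
\]
for every open $O\supseteq E$ and every concentrating sequence $(\xi_n)$.
\item $\At(ST)\subseteq\At(S)\At(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $x_1,\dots,x_N$ be distinct points with $a_T(x_i)>\delta$. Choose concentrating sequences with $\norm{1_{x_iU_n}T\xi_{n,i}}_2\ge\delta$. A limit measure $\mu$ as in Lemma \ref{atomic} has $\mu(\{x_i\})\ge\delta^2$. Therefore $N\delta^p\le N^{p/2}\norm T^p$, which bounds $N$.

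(2) Apply Lemma \ref{tight} to $\Sigma T\colon L^2(B)\to L^p(H;\mathcal H)$. We obtain a compact set $K_0$ with $\norm{1_{H\setminus K_0}\Sigma T}\le\varepsilon/2$. Put $K=K_0\overline B$. The function $\Sigma(1_{H\setminus K}T\xi_n)$ vanishes on $K_0$ and is dominated by $\Sigma T\xi_n$. So $\norm{1_{H\setminus K}T\xi_n}_B\le\varepsilon/2$.

Let $\delta>0$, let $E=\{x:a_T(x)>\delta\}$, and let $O\supseteq E$ be open. Any vague limit $\mu$ of a subsequence of $|T\xi_n|^2dx$ satisfies $\mu(\{x\})\le a_T(x)^2$. By Lemma \ref{atomic},
\[
\mu(K\setminus O)\le\delta^{2-p}\sum_x\mu(\{x\})^{p/2}\le\delta^{2-p}\norm T^p .
\]
Since $K\setminus O$ is compact, $\limsup_n\norm{1_{K\setminus O}T\xi_n}_2^2\le\delta^{2-p}\norm T^p$. The norms $\norm\cdot_2$ and $\norm\cdot_B$ are equivalent on $K$, so a small enough $\delta$ works.

(3) Let $x\notin\At(S)\At(T)$, and let $(\xi_n)$ be concentrating. We must show that $\norm{1_{xU_n}ST\xi_n}_2\to0$. Let $\varepsilon>0$ and take $E$ as in (2). For $z\in E$ we have $a_S(xz^{-1})=0$. The operator $\rho_z$ commutes with $S$ and is a multiple of a unitary on $L^2$. Hence
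\[
\norm{1_{xz^{-1}U_mz}\,S\,1_{U_mz}}_{L^2\to L^2}=\norm{1_{xz^{-1}U_m}\,S\,1_{U_m}}_{L^2\to L^2}\longrightarrow0 .
\]
Each $xz^{-1}U_mz$ is a neighbourhood of $x$, and $T\xi_n$ is bounded in $L^2(E')$ for the relatively compact set $E'=BE$. So we can fix $m$ such that the sets $U_mz$, $z\in E$, are disjoint and their union $O$ satisfies
\[
\limsup_n\norm{1_{xU_n}S1_OT\xi_n}_2\le\varepsilon.
\]
On the other hand,
\[
\norm{1_{xU_n}S1_{H\setminus O}T\xi_n}_2\le C\norm S\norm{1_{H\setminus O}T\xi_n}_B,
\]
where $C$ depends only on $x$ and $B$. Thus $\limsup_n\norm{1_{xU_n}ST\xi_n}_2\le(1+C\norm S)\varepsilon$.
\end{proof}

\section{Local homomorphisms}

\begin{definition}
A \emph{local homomorphism} from $G$ to $H$ is a continuous map $\theta\colon V\to H$, defined on an open neighbourhood $V$ of $e$, such that $\theta(st)=\theta(s)\theta(t)$ whenever $s,t,st\in V$. It is \emph{open} if it maps neighbourhoods of $e$ onto neighbourhoods of $e$. If an open local homomorphism exists, we say that $H$ is a \emph{local quotient} of $G$.
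\end{definition}

\begin{remark}\label{steinhaus}
If $\theta\colon V\to H$ is not open, then the $\sigma$-compact set $\theta(V)$ is null. Indeed, suppose that it is not null, and let $V_1$ be a compact symmetric neighbourhood of $e$ with $V_1^2\subseteq V$. Countably many sets $V_1t$ with $t\in V$ cover $V$, so countably many right translates of $\theta(V_1)$ cover $\theta(V)$. Then $|\theta(V_1)|>0$. By the Steinhaus--Weil theorem, $\theta(V_1^2)=\theta(V_1)\theta(V_1)^{-1}$ is a neighbourhood of $e$.
\end{remark}

We need three facts about Polish spaces \cite[8.38, 8.41, 18.10]{Kechris}:
\begin{itemize}
\item a Borel map has a continuous restriction to some comeagre set;
\item a Borel subset of a product is comeagre if and only if comeagre many of its sections are comeagre (Kuratowski--Ulam);
\item a Borel set with nonempty countable sections is the union of the graphs of a sequence of Borel maps (Lusin--Novikov).
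\end{itemize}

Say that $f\colon G\to H$ is \emph{affine on} a nonempty open set $U$ if there are a comeagre subset $U'\subseteq U$ and a local homomorphism $\theta$, whose domain contains $UU^{-1}$, such that
\[
f(k')=\theta(k'k^{-1})f(k)\qquad(k,k'\in U').
\]
This property passes to nonempty open subsets of $U$.

\begin{lemma}\label{pexider}
Let $f_1,f_2,f_3\colon G\to H$ be Borel maps, and let $V_1,V_2\subseteq G$ be nonempty open sets. Suppose that $f_3(km)=f_1(k)f_2(m)$ for comeagre many $(k,m)\in V_1\times V_2$. Then $f_3$ is affine on some nonempty open subset of $V_1V_2$.
\end{lemma}

\begin{proof}
Let $G'\subseteq G$ be a comeagre set on which $f_3$ is continuous. Let $V_1'$ be the comeagre set of those $k\in V_1$ for which the equation holds for comeagre many $m\in V_2$. Suppose that $k_n\in V_1'$ and $k_n\to k\in V_1$. We can choose $m\in V_2$ such that the equation holds at every $(k_n,m)$, and such that $km$ and all $k_nm$ lie in $G'$. Then $f_1(k_n)=f_3(k_nm)f_2(m)^{-1}$ converges. Hence $f_1|_{V_1'}$ extends to a continuous map $F_1$ on $V_1$. In the same way, $f_2$ agrees on a comeagre subset of $V_2$ with a continuous map $F_2$.

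By the Kuratowski--Ulam theorem and continuity, for comeagre many $g\in V_1V_2$ we have $F_1(k)F_2(k^{-1}g)=f_3(g)$ for all $k\in V_1\cap gV_2^{-1}$. By continuity again, the left side is independent of $k$ for every $g\in V_1V_2$. It defines a continuous map $F_3$, which equals $f_3$ on a comeagre subset of $V_1V_2$.

Fix $k_0\in V_1$, and put $\theta(t)=F_1(tk_0)F_1(k_0)^{-1}$ for $t\in V_1k_0^{-1}$. Then
\[
F_3(tg)=\theta(t)F_3(g)\qquad(t\in V_1k_0^{-1},\ g\in k_0V_2).
\]
Fix $g_0\in k_0V_2$, and let $V=\{t\in V_1k_0^{-1}:tg_0\in k_0V_2\}$. Computing $F_3(stg_0)$ in two ways shows that $\theta|_V$ is a local homomorphism. Now $f_3$ is affine on any nonempty open $U\subseteq k_0V_2$ with $UU^{-1}\subseteq V$.
\end{proof}

\begin{proposition}\label{null}
Let $S\subseteq G\times H$ be a Borel set whose sections $S_g$ are nonempty and countable. Suppose that $S_{gk}\subseteq S_gS_k$ for all $g,k\in G$. If $H$ is not a local quotient of $G$, then $\bigcup_gS_g$ is contained in a $\sigma$-compact null subset of $H$.
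\end{proposition}

\begin{proof}
Write $S_g=\{f_i(g):i\in\mathbb N\}$ with Borel maps $f_i$. Fix $l\in\mathbb N$ and a nonempty open set $O\subseteq G$. The open set $\{(k,m):km\in O\}$ is covered by the countably many Borel sets on which $f_l(km)=f_i(k)f_j(m)$. One of these is comeagre in an open rectangle contained in it. By Lemma \ref{pexider}, $f_l$ is affine on some open subset of $O$.

Fix a countable base of $G$. For $i,j\in\mathbb N$ and a basic set $U$ on which $f_i$ is affine, let $S(i,j,U)$ be the set of pairs $(g,x)\in S$ such that
\[
x=f_i(k)f_j(k^{-1}g)\qquad\text{for comeagre many }k\in U .
\]
These sets cover $S$. Indeed, given $(g,x)\in S$, every $k\in G$ satisfies this equation for some $i,j$. For some $i,j$ it therefore holds comeagrely in a nonempty open set, and we can shrink that set by the first paragraph.

Let $\theta$ be the local homomorphism attached to $f_i$ and $U$. Suppose that $(g,x)$ and $(tg,x')$ belong to $S(i,j,U)$ and that $t\in UU^{-1}$. For comeagre many $k$ in the nonempty open set $U\cap t^{-1}U$ we have
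\[
x'=f_i(tk)f_j(k^{-1}g)=\theta(t)f_i(k)f_j(k^{-1}g)=\theta(t)x .
\]
The projection of $S(i,j,U)$ to $G$ is covered by countably many sets $UU^{-1}g$ with $g$ in that projection. Hence its projection to $H$ is covered by countably many right translates of $\theta(UU^{-1})$. These are $\sigma$-compact, and they are null by Remark \ref{steinhaus}.
\end{proof}

\section{$L^p$-rigidity for non-isometric isomorphisms}

Let $\sigma$ and $\kappa$ be normalized continuous $2$-cocycles on $G$ and $H$. Until Theorem \ref{main} we assume that $1<p<2$. Fix a compact symmetric neighbourhood $D$ of $e$ in $G$, and normalize the Haar measure so that $|D|=1$. For a nonzero measure space $\Omega$, put
\[
\mathcal L=L^p(G\times\Omega;\mathcal H),\qquad\mathcal N=L^p(H;\mathcal H).
\]
The algebra $CV_p(G,\sigma)$ acts on $\mathcal L$ in the first variable, and supports of elements of $\mathcal L$ refer to that variable. For a bounded operator $Q\colon\mathcal L\to\mathcal N$, a vector $Y\in\mathcal L$ and a compact set $K\subseteq G$, put
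\[
I_K(Q,Y)=\Big(\int_K\norm{Q\lambda_g^{-1}Y}^pdg\Big)^{1/p}.
\]
The next lemma says that if $Q$ nearly annihilates the translates of $Y$, then it nearly annihilates those of $vY$. The point is that the estimate is uniform, and that no amenability is needed.

\begin{lemma}\label{transfer}
Let $v\in CV_p(G,\sigma)$. Let $X$ be a bounded operator from a Hilbert space to $\mathcal L$, all of whose values are supported in a compact set $K_1$. For every $\delta>0$ there are a compact set $K\subseteq G$ and a constant $C$ such that
\[
I_D(Q,vX\xi)\le C\,I_K(Q,X\xi)+\delta\norm Q
\]
for all $Q$ and all $\xi$ with $\norm\xi\le1$.
\end{lemma}

\begin{proof}
For $Y\in\mathcal L$ define $\widetilde Y\in L^p(G;\mathcal L)$ by $\widetilde Y(g)=1_D(g)\lambda_g^{-1}Y$. Let $\Psi_Y=(v\otimes\mathrm{id})\widetilde Y$, where $v$ acts in the new variable $g$. For a compact set $L\subseteq G$, put
\[
v_LY=\int_L\lambda_g\Psi_Y(g)\,dg .
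\]
By H\"older's inequality, $\norm{v_L}\le|L|^{1/p'}\norm v$. We claim that if $Y$ is supported in $K_1$, then
\begin{equation}\label{claim}
I_D(Q,vY)\le|L|^{1/p'}\norm v\,I_K(Q,Y)+C_1\norm Q\norm{1_{G\setminus L}\Psi_Y},
\end{equation}
where $K=(LD)^{-1}D$ and $C_1=|(DK_1)^{-1}|^{1/p'}$. The lemma follows from the claim by applying Lemma \ref{tight} to the operator $\xi\mapsto\Psi_{X\xi}$ to choose $L$.

It suffices to prove \eqref{claim} for the operators $vb_j$, which converge strongly to $v$ and have norm at most $\norm v$. Right convolution by a function in $C_c(G)$ is an integral of the operators $\rho_y$, so it commutes with $v$. Hence $vb_j$ acts on compactly supported functions as twisted convolution by $vf_j\in L^p(G)$. We may therefore assume that $v$ itself acts in this way, with kernel $a\in L^p(G)$.

We use the identity
\begin{equation}\label{cocycle}
\lambda_g^{-1}\lambda_s=\sigma(s,s^{-1}g)\lambda_{s^{-1}g}^{-1}.
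\end{equation}
It gives
\[
\lambda_g\Psi_Y(g)=\int a(s)1_D(s^{-1}g)\lambda_sY\,ds.
\]
Thus $v_L$ is the extension to $\mathcal L$ of $\lambda(\phi a)$, where $\phi(s)=|L\cap sD|$ is supported in $LD$. Moreover,
\[
vY-v_LY=\int_{G\setminus L}\lambda_g\Psi_Y(g)\,dg,
\]
with the integral converging locally on $G$. Each $\Psi_Y(g)$ is supported in $DK_1$. So at a point $t\in G$ only the elements $g\in t(DK_1)^{-1}$ contribute to this integral. H\"older's inequality and Fubini's theorem now give
\[
\norm{vY-v_LY}\le C_1\norm{1_{G\setminus L}\Psi_Y}.
\]

Finally, let $\Theta(g)=1_K(g)Q\lambda_g^{-1}Y$, an element of $L^p(G;\mathcal N)$. By \eqref{cocycle}, for $k\in D$ we have
\[
Q\lambda_k^{-1}v_LY=\int(\phi a)(s)\sigma(s,s^{-1}k)\Theta(s^{-1}k)\,ds=(\lambda(\phi a)\Theta)(k).
\]
Hence $I_D(Q,v_LY)\le\norm{v_L}I_K(Q,Y)$, and \eqref{claim} follows.
\end{proof}

\begin{proposition}\label{key}
Let $W\colon L^p(G\times\Omega)\to L^p(H)$ be a bounded operator with a bounded right inverse $J$. Suppose that
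\begin{enumerate}
\item for every $g\in G$ there is $u_g\in CV_p(H,\kappa)$ with $W\lambda_g=u_gW$, and
\item for every $h\in H$ there is $v_h\in CV_p(G,\sigma)$ with $Wv_h=\lambda_hW$.
\end{enumerate}
Then $H$ is a local quotient of $G$.
\end{proposition}

\begin{proof}
Suppose not. We have $u_g=W\lambda_gJ$. So $u$ is strongly continuous, $u_e=1$, $u_gu_k=\sigma(g,k)u_{gk}$, and $\norm{u_g^{\pm1}}\le C_0:=\norm W\norm J$. We extend $W$ and $J$ to operators between $\mathcal L$ and $\mathcal N$.

\emph{Step 1: the atoms lie in a null set.}
The number $\norm{1_{xU_n}u_g1_{U_n}}_{L^2\to L^2}$ is the supremum of $|\langle u_g\xi,\lambda_x\eta\rangle|$ over $\xi,\eta\in C_c(U_n)$ in the unit ball of $L^2$. It is therefore lower semicontinuous in $(g,x)$, and the set $S$ with sections $S_g=\At(u_g)$ is Borel. By Proposition \ref{atoms}, these sections are countable and $S_{gk}\subseteq S_gS_k$. They are nonempty because $e\in S_e\subseteq S_gS_{g^{-1}}$. By Proposition \ref{null} there is a null set $Z$, the union of an increasing sequence of compact sets $Z_j$, which contains every $S_g$. Hence
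\begin{equation}\label{inZ}
\At(u_g^{-1}\lambda_h)\subseteq Zh\qquad(g\in G,\ h\in H).
\end{equation}

\emph{Step 2: test vectors.}
Fix a concentrating sequence with $\norm{\xi_n}_2=1$. By Fatou's lemma, $\liminf_n\norm{\xi_n}_B\ge|B|^{1/p}$. With $\varepsilon=|B|^{1/p}/(3C_0)$ we get
\begin{equation}\label{big}
\liminf_n\norm{u_g^{-1}\lambda_h\xi_n}_B\ge3\varepsilon\qquad(g\in G,\ h\in H).
\end{equation}
Apply Lemma \ref{tight} to $J\Sigma\colon L^2(B)\to\mathcal L$. We find a compact set $K_1\subseteq G$ such that $X=1_{K_1}J\Sigma$ satisfies $\norm{WX-\Sigma}\le\varepsilon/C_0$. Put $X_n=X\xi_n$ and $F_n=WX_n$.

For a Borel set $O\subseteq H$, define a contraction $M_O$ on $\mathcal N$ by
\[
(M_OF)(x)(y)=1_O(xy)F(x)(y).
\]
Then $M_O\Sigma\zeta=\Sigma(1_O\zeta)$. Since $W\lambda_g^{-1}v_hX_n=u_g^{-1}\lambda_hF_n$, Lemma \ref{square} gives
\begin{equation}\label{compare}
\norm{M_OW\lambda_g^{-1}v_hX_n}\ge\norm{1_Ou_g^{-1}\lambda_h\xi_n}_B-\varepsilon .
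\end{equation}

\emph{Step 3: the choice of $h$.}
For $F\in\mathcal N$, the formula
\[
m_F(O)=\int_{\{F\neq0\}}\norm{F(x)}^{p-2}\norm{(M_OF)(x)}^2dx
\]
defines a Borel measure on $H$ of total mass $\norm F^p$. By H\"older's inequality,
\[
\norm{M_OF}^p\le m_F(O)^{p/2}\norm F^{p(1-p/2)}.
\]
Let $K$ run through a countable family of compact sets whose interiors increase to $G$. Put $\nu_{n,K}=\int_Km_{u_g^{-1}F_n}\,dg$. For each $K$ these measures have bounded mass, and
\begin{equation}\label{control}
I_K(M_OW,X_n)^p\le C_K\,\nu_{n,K}(O)^{p/2},
\end{equation}
with $C_K$ independent of $n$ and $O$. Passing to a subsequence, we may assume that $\nu_{n,K}$ converges vaguely to a finite measure $\nu_K$ for each $K$.

Since $Z$ is null, Fubini's theorem gives
\[
\int_H\nu_K(Zh)\,dh=\int_H|Z^{-1}z|\,d\nu_K(z)=0 .
\]
So we can fix $h\in H$ such that $\nu_K(Zh)=0$ for all $K$. For each $j$ and $K$, the compact set $Z_jh$ then has compact neighbourhoods of arbitrarily small $\nu_K$-measure. By \eqref{control},
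\[
\inf_O\ \limsup_nI_K(M_OW,X_n)=0,
\]
where $O$ runs over the open sets containing $Z_jh$. Lemma \ref{transfer}, applied to $v_h$ and $X$, now yields
\begin{equation}\label{small}
\inf_O\ \limsup_nI_D(M_OW,v_hX_n)=0\qquad\text{for every }j .
\end{equation}

\emph{Step 4: the contradiction.}
Let $g\in D$. By Proposition \ref{atoms}(2), \eqref{inZ} and \eqref{big}, there is a finite set $E_g\subseteq Zh$ such that
\[
\liminf_n\norm{1_Ou_g^{-1}\lambda_h\xi_n}_B\ge2\varepsilon
\]
for all open $O\supseteq E_g$. The sets $\{g\in D:E_g\subseteq Z_jh\}$ cover $D$, so for some $j$ this set has outer measure $d>0$. By \eqref{compare} and Fatou's lemma,
\[
\liminf_nI_D(M_OW,v_hX_n)^p\ge\varepsilon^pd
\]
for every open $O\supseteq Z_jh$. This contradicts \eqref{small}.
\end{proof}

\begin{theorem}\label{main}
Let $p\in(1,\infty)\setminus\{2\}$. Let $G$ and $H$ be second countable locally compact groups with continuous $2$-cocycles $\sigma$ and $\kappa$. Assume one of the following:
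\begin{enumerate}
\item[(a)] a convolution algebra of $(G,\sigma)$ on $L^p$ is similar to a convolution algebra of $(H,\kappa)$ on $L^p$;
\item[(b)] $G$ is compact, and $F^p_\lambda(G,\sigma)$ and $F^p_\lambda(H,\kappa)$ are isomorphic as complex algebras.
\end{enumerate}
Then each of $G$ and $H$ is a local quotient of the other.
\end{theorem}

\begin{proof}
By Remark \ref{dual} we may assume that $p<2$.

(a) Let $W$ implement the similarity. The operator $\lambda_g$ is the strong limit of $\lambda_gb_j\in F^p_\lambda(G,\sigma)$, and $CV_p(H,\kappa)$ is strongly closed. So $W\lambda_gW^{-1}\in CV_p(H,\kappa)$. Likewise $W^{-1}\lambda_hW\in CV_p(G,\sigma)$. Now apply Proposition \ref{key} to $W$ and to $W^{-1}$, with $\Omega$ a point.

(b) Let $\Phi\colon F^p_\lambda(G,\sigma)\to F^p_\lambda(H,\kappa)$ be an isomorphism. By the Peter--Weyl theorem for the central extension defined by $\sigma$, the finite-dimensional irreducible invariant subspaces span a dense subspace of $L^p(G)$. Hence $F^p_\lambda(G,\sigma)$ is semisimple. A homomorphism from a Banach algebra onto a semisimple Banach algebra is continuous \cite{Johnson}, so $\Phi^{-1}$ and $\Phi$ are bounded.

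The Peter--Weyl theorem also provides a nonzero finite-dimensional left ideal of $F^p_\lambda(G,\sigma)$. Applying its image under $\Phi$ to a suitable vector gives a nonzero finite-dimensional $\lambda(H)$-invariant subspace of $L^p(H)$. If $H$ were not compact, the isometries $\lambda_h$ would tend weakly to zero as $h\to\infty$, which is impossible on such a subspace. So $H$ is compact. By symmetry, it suffices to show that $H$ is a local quotient of $G$.

The vectors $\Phi(a)\xi$ span a dense subspace of $L^p(H)$. Therefore the bounded sequence $\Phi(\lambda_gb_j)$ converges strongly to an operator $u_g\in CV_p(H,\kappa)$ with $u_g\Phi(a)=\Phi(\lambda_ga)$. This identity shows that $u$ is bounded and strongly continuous, that $u_gu_k=\sigma(g,k)u_{gk}$, and that $\Phi(\lambda(f))=\int f(g)u_g\,dg$. In the same way, if $b_j'$ is the approximate identity for $H$, then $\Phi^{-1}(\lambda_hb_j')$ converges strongly to some $v_h\in CV_p(G,\sigma)$.

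Take $\Omega=H$, and identify $L^p(G\times H)$ with $L^p(G;L^p(H))$. Define
\[
WY=\int_Gu_gY(g)\,dg,\qquad(J\xi)(g)=|G|^{-1}u_g^{-1}\xi .
\]
These operators are bounded, $WJ=1$, and $W\lambda_g=u_gW$. Hence $Wa=\Phi(a)W$ for all $a\in F^p_\lambda(G,\sigma)$. Taking $a=\Phi^{-1}(\lambda_hb_j')$ and passing to the limit gives $Wv_h=\lambda_hW$. So Proposition \ref{key} applies.
\end{proof}

\begin{corollary}\label{lie}
Assume the hypotheses of Theorem \ref{main}. If $G$ is a real or $\ell$-adic Lie group, then so is $H$, and their Lie algebras are isomorphic. In particular, if $G$ and $H$ are connected real Lie groups that are both simply connected, or that both have trivial centre, then $G\cong H$.
\end{corollary}

\begin{proof}
In the real case, an open local homomorphism lifts to a continuous open homomorphism from the universal cover of the identity component of $G$ to $H$. In the $\ell$-adic case it restricts to one on a compact open subgroup of $G$. In both cases an open subgroup of $H$ is a Hausdorff quotient of a Lie group with Lie algebra $\mathfrak g$. So $H$ is a Lie group of the same kind, and $\mathfrak h$ is a quotient of $\mathfrak g$. By symmetry $\mathfrak g$ is a quotient of $\mathfrak h$, and hence $\mathfrak g\cong\mathfrak h$. Connected Lie groups of the two stated types are determined by their Lie algebras.
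\end{proof}

\section{$L^p$-operator algebras of compact abelian groups}

In this section $1<p<\infty$, the cocycles are trivial, and $G$ and $H$ are compact abelian groups with Haar probability measures. Then $CV_p(G)$ is the algebra of $L^p$-multipliers on $\widehat G$. The algebra $F^p_\lambda(G)$ is the closed span of the rank one projections onto the characters.

By a \emph{system} we mean a Banach space with a distinguished linearly independent subset whose span is dense. Direct sums of systems are formed in the obvious way. We write $\mathcal X\approx\mathcal Y$ if some Banach space isomorphism maps one distinguished set onto the other. We write $\mathcal X\preceq\mathcal Y$ if $\mathcal Y\approx\mathcal X\oplus\mathcal X'$ for some system $\mathcal X'$.

For a countable abelian group $\Gamma$, let $[\Gamma]$ be the space $L^p(\widehat\Gamma)$ with its characters as the distinguished set. If $\Lambda\le\Gamma$, then the conditional expectation shows that $[\Lambda]\preceq[\Gamma]$. If $\Lambda$ has finite index $d$, then $[\Gamma]\approx[\Lambda]^d$. By Fubini's theorem, $[\Gamma]\approx[\Gamma']$ implies $[\Lambda\times\Gamma]\approx[\Lambda\times\Gamma']$ for every $\Lambda$.

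\begin{lemma}\label{split}
If $\Gamma_0\le\Gamma$ is finitely generated, then $[\Gamma]\approx[\Gamma_0\times\Gamma/\Gamma_0]$.
\end{lemma}

\begin{proof}
Write $\Gamma_0$ as a product of cyclic groups. By induction we may assume that $\Gamma_0=\langle\gamma\rangle$. Let $G=\widehat\Gamma$ and $K=\ker\gamma$, so that $\widehat K=\Gamma/\Gamma_0$. Let $R=\mathbb R$ if $\gamma$ has infinite order, and $R=\frac1m\mathbb Z$ if it has order $m$.

There is a continuous homomorphism $\alpha\colon R\to G$ with $\gamma(\alpha(t))=e^{2\pi it}$. In the first case we dualize a homomorphism $\Gamma\to\mathbb R$ sending $\gamma$ to $1$. In the second we choose $\alpha(1/m)$ directly. Identify $I=R\cap[0,1)$ with $\widehat{\Gamma_0}$. Then $(t,k)\mapsto\alpha(t)k$ is a measure preserving Borel bijection $I\times K\to G$.

Put $k_1=\alpha(1)\in K$. For $\psi\in\widehat K$, define $s(\psi)\in[0,1)$ by $\psi(k_1)=e^{2\pi is(\psi)}$. In the coordinates $(t,k)$, the characters of $G$ are exactly the functions
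\[
e^{2\pi its(\psi)}\,e^{2\pi int}\psi(k),
\]
where $\psi\in\widehat K$ and $n\in\mathbb Z$, taken modulo $m$ in the finite case. So it suffices to show that $e^{\pm2\pi its}$, $t\in[0,1]$, are uniformly bounded multipliers on $L^p(K)$. This holds if $s$ itself is a multiplier. We have
\[
s(\psi)=\frac12-\frac12\,1_{\{\psi(k_1)=1\}}-\lim_{N\to\infty}\sum_{0<|j|\le N}\frac{\psi(k_1)^j}{2\pi ij}.
\]
The second term is a multiple of the symbol of a conditional expectation. The third is a multiple of the symbol of the ergodic Hilbert transform of translation by $k_1$. That operator is bounded on $L^p$ by M.~Riesz's theorem and transference \cite{CW}.
\end{proof}

\begin{lemma}\label{double}
If $\Gamma$ is infinite, then $[\Gamma]\approx[\Gamma]\oplus[\Gamma]$.
\end{lemma}

\begin{proof}
If $\Gamma$ has an element of infinite order, then by Lemma \ref{split} we may assume that $\Gamma=\mathbb Z\times\Gamma'$. This group is isomorphic to a subgroup of index two, and we are done.

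Otherwise $\Gamma$ is the union of finite subgroups $\{1\}=N_0\subsetneq N_1\subsetneq\cdots$. Let $\mathbb E_n$ be the conditional expectation onto the span of $N_n$, and let $\mathbb E_{-1}=0$. Let $\mathcal Y$ be the space of sequences $(f_n)_{n\ge0}\in L^p(\widehat\Gamma;\ell^2)$ with $\mathbb E_nf_n=f_n$. Its distinguished vectors are the sequences whose only nonzero entry is an element of $N_n$ in position $n$, for some $n$.

We use two martingale inequalities. By Stein's inequality \cite{Stein}, the map $(f_n)\mapsto(\mathbb E_{n-1}f_n)$ is bounded on $L^p(\widehat\Gamma;\ell^2)$. By Burkholder's inequality \cite{Burk}, the map $f\mapsto(\mathbb E_nf-\mathbb E_{n-1}f)_n$ is an isomorphism of $L^p(\widehat\Gamma)$ onto
\[
\mathcal Y_0=\{(f_n)\in\mathcal Y:\mathbb E_{n-1}f_n=0\text{ for all }n\}.
\]
Thus $\mathcal Y_0\approx[\Gamma]$. The first map is a projection on $\mathcal Y$, with kernel $\mathcal Y_0$ and with range a shifted copy of $\mathcal Y$. Hence $\mathcal Y\approx[\Gamma]\oplus\mathcal Y$.

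Now choose $\gamma_n\in N_n\setminus N_{n-1}$ for $n\ge1$, and put $\gamma_0=1$. The map $(f_n)\mapsto(0,\gamma_1f_0,\gamma_2f_1,\dots)$ embeds $\mathcal Y$ isometrically in $\mathcal Y_0$ and preserves distinguished vectors. Its range is that of the projection
\[
(d_n)\mapsto\big(\gamma_n\mathbb E_{n-1}(\overline{\gamma_n}d_n)\big).
\]
This projection is bounded by Stein's inequality, and it fixes or kills each distinguished vector. So $[\Gamma]\approx\mathcal Y\oplus\mathcal X'$ for some $\mathcal X'$. It follows that
\[
[\Gamma]\approx\mathcal Y\oplus\mathcal X'\approx[\Gamma]\oplus\mathcal Y\oplus\mathcal X'\approx[\Gamma]\oplus[\Gamma].\qedhere
\]
\end{proof}

\begin{theorem}\label{abelian}
Let $p\in(1,\infty)\setminus\{2\}$, and let $G$ and $H$ be infinite compact metrizable abelian groups. The following are equivalent:
\begin{enumerate}
\item $F^p_\lambda(G)$ and $F^p_\lambda(H)$ are isomorphic as complex algebras;
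\item the multiplier algebras $CV_p(G)$ and $CV_p(H)$ are isomorphic as complex algebras;
\item some bijection $\widehat G\to\widehat H$ extends to a Banach space isomorphism $L^p(G)\to L^p(H)$;
\item each of $G$ and $H$ is a local quotient of the other.
\end{enumerate}
\end{theorem}

\begin{proof}
An isomorphism as in (3) conjugates the operators that are diagonal with respect to the characters of $G$ onto those diagonal with respect to the characters of $H$. This gives (2).

An isomorphism as in (2) is bicontinuous, since the algebras are commutative and semisimple. It preserves minimal idempotents, and hence their closed span. This gives (1).

That (1) implies (4) is Theorem \ref{main}(b).

Assume (4), and let $\theta\colon V\to H$ be an open local homomorphism from $G$. Choose a finitely generated subgroup $\Gamma_0\le\widehat G$ whose annihilator $K$ is contained in $V$, and let $n$ be its rank. Then $L=\theta(K)$ is a closed subgroup of $H$, and $\widehat L$ embeds in $\widehat K$.

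The map $\theta$ induces an open local homomorphism from the $n$-dimensional Lie group $G/K$ to $H/L$. As in Corollary \ref{lie}, $H/L$ is a compact Lie group of dimension $m\le n$. Its dual $\Lambda_0\le\widehat H$ is therefore finitely generated of rank $m$. Let $d$ be the order of the torsion subgroup of $\Lambda_0$. By Lemmas \ref{split} and \ref{double},
\[
[\widehat H]\approx[\Lambda_0\times\widehat L]\approx[\mathbb Z^m\times\widehat L]^d
\preceq[\Gamma_0\times\widehat K]^d\approx[\widehat G]^d\approx[\widehat G].
\]
Write $[\widehat G]\approx[\widehat H]\oplus\mathcal X'$. Lemma \ref{double} then gives
\[
[\widehat G]\approx[\widehat H]\oplus[\widehat H]\oplus\mathcal X'\approx[\widehat H]\oplus[\widehat G].
\]
By symmetry $[\widehat H]\approx[\widehat G]\oplus[\widehat H]$. Hence $[\widehat G]\approx[\widehat H]$, which is (3).
\end{proof}

\begin{example}
Consider the tori $\mathbb T^n$ for $1\le n\le\infty$, the groups $\mathbb Z_\ell$ of $\ell$-adic integers, and the groups $(\mathbb Z/\ell\mathbb Z)^{\mathbb N}$, where $\ell$ is prime. Each of the following properties passes to local quotients: being a Lie group of dimension at most $n$, being totally disconnected, having an open pro-$\ell$ subgroup, and having an open subgroup of finite exponent. These properties separate the groups in the list. So for $p\in(1,\infty)\setminus\{2\}$ their multiplier algebras are pairwise non-isomorphic.

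In particular, no rearrangement of the Walsh system is equivalent in $L^p$ to the trigonometric system. Neither is any rearrangement of the trigonometric system in two or more variables.
\end{example}

\begin{example}
By Lemma \ref{split}, the dyadic solenoid, which is connected, and the group $\mathbb T\times\mathbb Z_2$ have similar $L^p$-operator algebras for all $1<p<\infty$. So the conclusion of Theorem \ref{main} cannot be strengthened to an isomorphism between open subgroups.

It cannot be strengthened to local isomorphism either. The groups
\[
G=(\mathbb Z/4\mathbb Z)^{\mathbb N},\qquad H=(\mathbb Z/4\mathbb Z)^{\mathbb N}\times(\mathbb Z/2\mathbb Z)^{\mathbb N}
\]
are quotients of each other, so their algebras are similar by Theorem \ref{abelian}. But the group $\{x\in K:2x=0\}/2K$ is finite for every open subgroup $K$ of $G$, and infinite for every open subgroup $K$ of $H$.
\end{example}

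\end{document}
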